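\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[The realization problem for canonical rings]{The realization problem for canonical rings and plurigenera}
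\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which graded algebras coincide, in all degrees, with the canonical ring of a smooth complex projective variety. We prove that every positively graded ring with log terminal singularities does, whatever its grading. We determine all canonical rings in Kodaira dimension one. For varieties with a good minimal model we also determine all canonical rings generated in degree one. As applications, every rational polytope is the Fine interior of a lattice polytope of larger dimension, and every numerical semigroup is the set of degrees of the nonzero plurigenera of a variety of general type.
\end{abstract}

\maketitle

\section{Introduction}

The canonical ring
\[ R(X)=\bigoplus_{m\ge0}H^0(X,mK_X) \]
of a smooth complex projective variety $X$ is a birational invariant. Its Hilbert function is the sequence of plurigenera $P_m(X)$. The ring $R(X)$ is a finitely generated normal domain \cite{FM00,BCHM10}. The \emph{realization problem} asks which graded domains are isomorphic to some $R(X)$, and hence which sequences are sequences of plurigenera. No restriction is placed on $\dim X$.

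By a theorem of Demazure \cite{Dem88}, a finitely generated normal graded domain $R$ with $R_0=\C$ and $\dim R\ge2$ has the form
\begin{equation}\label{dem}
R=R(Y,D,b):=\bigoplus_{k\ge0}H^0(Y,\lfloor kD\rfloor)\,z^k,\qquad \deg z=b .
\end{equation}
Here $Y=\Proj R$, and $D$ is an ample $\Q$-Cartier $\Q$-divisor on $Y$. We write $q_P$ for the denominator of the coefficient of a prime divisor $P$ in $D$ and, following Watanabe \cite{Wat81}, consider
\[ B_D:=\sum_P\Big(1-\frac1{q_P}\Big)P . \]

For varieties of general type the problem is a restatement of the definition of a canonical model: $b=1$, $D=K_Y$, and $Y$ has canonical singularities \cite{Reid87}. For elliptic surfaces the ring is given by Kodaira's canonical bundle formula. In higher dimension the formulas of Fujino--Mori \cite{FM00} and Ambro \cite{Amb04,Amb05} give necessary conditions on $(Y,D)$.

Less is known about existence. Ballico, Pignatelli and Tasin \cite{BPT13} and Esser, Totaro and Wang \cite{ETW23} constructed varieties of general type whose first plurigenera vanish in a long range. The Kodaira dimension and the plurigenera of a nondegenerate hypersurface in a torus can be read off from the Fine interior of its Newton polytope \cite{Bat17,Bat23,Gie21}, and Bohnert \cite{Boh24} gave tests for a polytope to be a Fine interior in a given lattice. We know of no earlier result that prescribes the whole ring within a general class.

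The difficulty lies in the small degrees. A relation $K_X\sim_\Q f^*D$ on a fibration $f\colon X\to Y$ controls only a Veronese subring. Moreover, a log terminal total space is not enough, because its pluricanonical forms may acquire poles on a resolution.

In Section 2 we define admissible forms on a graded ring. Admissibility asks for positive log discrepancies only at those integral valuations which do not lie too deep over the vertex of $\Spec R$.

In Section 3 we prove that a graded ring with an admissible form is a canonical ring, and that so are its rings of invariants under finite groups preserving the form (Theorem \ref{main}). In particular, \emph{every positively graded ring with log terminal singularities is the canonical ring of a smooth projective variety} (Corollary \ref{klt}). The variety is a hypersurface given by a Laurent polynomial whose coefficients are rational functions on $\Spec R$. We estimate the orders of its Poincar\'e residue by a relative form of the Newton polytope computation in \cite[Theorem 2.23]{Bat17}.

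In Section 4 we solve the realization problem in Kodaira dimension one (Theorem \ref{curve}). \emph{For a smooth curve $C$, the ring $R(C,D,b)$ is a canonical ring if and only if}
\begin{equation}\label{cond}
\deg D>b\deg(K_C+B_D)\qquad\text{or}\qquad D\sim_\Q b(K_C+B_D).
\end{equation}
We also solve it for rings generated in degree one and varieties with a good minimal model (Theorem \ref{standard}). The existence of good minimal models in general has been announced recently \cite{OAI26,LA26}; we do not use it. We do not obtain a criterion for all graded rings of dimension at least three. For these, a gap remains between the sufficient condition of Theorem \ref{main} and the necessary condition of Proposition \ref{nec}.

In Section 5 we show that every rational polytope is a Fine interior, and that its Ehrhart function is a sequence of plurigenera (Theorem \ref{fine}).

In Section 6 we realize any finite part of a log terminal graded ring by a variety of general type (Theorem \ref{gt}). It follows that \emph{the sets $\{m\ge0: P_m(X)>0\}$ with $X$ of general type are exactly the numerical semigroups} (Corollary \ref{semi}).

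\section{Graded rings and admissible forms}

We begin with log discrepancies on a function field $F$ over $\C$.

\begin{definition}
By a \emph{valuation} of $F$ we mean either the trivial valuation or $w=e\cdot\ord_E$, where $e$ is a positive integer and $E$ is a prime divisor on a smooth model of $F$. For a nonzero rational $r$-canonical form $\sigma$ we put
\[ A_\sigma(w):=e\Big(1+\frac{\ord_E\sigma}{r}\Big), \]
and $A_\sigma(w):=0$ if $w$ is trivial.
\end{definition}

One has $A_{\sigma^k}=A_\sigma$ and $A_{a\sigma}(w)=A_\sigma(w)+w(a)/r$ for $a\in F^*$. If $w'$ is a valuation of a finite extension of $F$, then $A_\sigma(w')=A_\sigma(w'|_F)$ by the Hurwitz formula.

\begin{prop}\label{ext}
Let $w'$ be a valuation of $F(\xi_1,\dots,\xi_k)$. Put $w=w'|_F$ and $\sigma'=\sigma\wedge(\dlog\xi_1\wedge\dots\wedge\dlog\xi_k)^r$. Then $w$ is a valuation of $F$, and the following hold.

{\rm (i)} $A_{\sigma'}(w')\ge A_\sigma(w)$.

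{\rm (ii)} Equality holds if $w'$ is a \emph{monomial extension} of $w$, that is, if for some $\theta\in\Z^k$ one has $w'(\sum a_\nu\xi^\nu)=\min_\nu\big(w(a_\nu)+\langle\nu,\theta\rangle\big)$.

{\rm (iii)} If $w$ is trivial, $w'$ is nontrivial and all $w'(\xi_i)=0$, then $A_{\sigma'}(w')>0$.
\end{prop}

\begin{proof}
The restriction $w$ is trivial or divisorial by Abhyankar's inequality and \cite[Lemma 2.45]{KM98}. Choose a smooth model $U$ of $F$ on which $w$ is a multiple of the order along a smooth divisor $E$ (empty if $w$ is trivial), and on which $\dv\sigma$ is supported in $E$. Then $w'$ has a centre on $U\times(\PP^1)^k$. Let $\Sigma$ be the sum of the preimages of $E$ and of the toric boundary. The difference $A_{\sigma'}(w')-A_\sigma(w)$ is the log discrepancy of $w'$ with respect to the simple normal crossing divisor $\Sigma$. It is nonnegative, it vanishes for monomial extensions, and it is positive if $w'$ is nontrivial with centre not contained in $\Sigma$.
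\end{proof}

From now on a \emph{graded ring} is a finitely generated normal domain $R=\bigoplus_{m\ge0}R_m$ with $R_0=\C$ and $R\ne\C$. We put $S=\Spec R$, $K=\C(S)$, $Y=\Proj R$ and $L=\C(Y)$. The grading is an action of $\C^*$ on $S$ with a unique fixed point, the \emph{vertex}. Rational functions and forms which are eigenvectors of this action are called homogeneous, with the convention $\deg d\psi=\deg\psi$. Let $b$ be the greatest common divisor of the degrees occurring in $R$. Then $K=L(z)$ for any $z\in K$ of degree $b$. The $\C^*$-invariant valuations of $K$ are the monomial extensions of valuations of $L$.

\begin{definition}
The \emph{level} of a valuation $w$ of $K$ is
\[ \eps(w):=\min\{\,w(\psi)/m\;:\;m>0,\ 0\ne\psi\in R_m\,\}. \]
\end{definition}

\begin{remark}\label{level}
The minimum is attained on any system of homogeneous generators of $R$. Let $q$ be a common multiple of their degrees. Then $q\,\eps(w)\in\Z$, and the minimum of $w$ on $R_n$ equals $n\,\eps(w)$ whenever $q$ divides $n$. The valuation $w$ has a centre on $S$ if and only if $\eps(w)\ge0$, and this centre is the vertex if and only if $\eps(w)>0$. If $R$ is integral over a graded subring, the level can be computed in that subring, as one sees from homogeneous equations of integral dependence.
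\end{remark}

\begin{definition}\label{adm}
A \emph{boundary form of weight $\alpha\in\Q$} on $R$ is a homogeneous rational $r$-canonical form $\sigma$ on $S$, of degree $r\alpha$, which vanishes along no prime divisor of $S$. It is \emph{admissible} if $\alpha\ge-1$ and
\[ A_\sigma(w)>0\quad\text{for all nontrivial invariant valuations $w$ with } 0\le\eps(w)<1 . \]
\end{definition}

\begin{example}\label{lt}
We call $R$ \emph{log terminal} if there is an effective $\C^*$-invariant $\Q$-divisor $\Gamma$ such that $(S,\Gamma)$ is Kawamata log terminal (klt). For suitable $r$ the module of sections of $r(K_S+\Gamma)$ is graded and invertible, so it has a homogeneous generator $\sigma$. This is a boundary form, and $A_\sigma$ is the log discrepancy of $(S,\Gamma)$. Thus $A_\sigma(w)>0$ for every nontrivial $w$ with $\eps(w)\ge0$. The valuation defined by the grading has log discrepancy $\alpha$, so $\alpha>0$. Hence $\sigma$ is admissible.
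\end{example}

Boundary forms can also be obtained from the description \eqref{dem}.

\begin{prop}\label{dict}
Let $R=R(Y,D,b)$ with $\dim Y\ge1$. Let $B\ge B_D$ be a $\Q$-divisor with $K_Y+B\sim_\Q-\frac\alpha bD$. Then $R$ has a boundary form $\sigma$ of weight $\alpha$ with the following property. If $w$ is the invariant valuation with $w|_L=e\cdot\ord_E$, $e\ge0$, and $w(z)=\theta$, then
\begin{equation}\label{formula}
\eps(w)=\frac{\theta-e\ord_ED}{b},\qquad A_\sigma(w)=e\cdot a(E)+\alpha\,\eps(w),
\end{equation}
where $a(E)$ is the log discrepancy of $E$ with respect to $(Y,B)$.
\end{prop}

\begin{proof}
The first formula holds because $|kD|$ is base point free for sufficiently divisible $k$. Let $K_Y=\dv\omega_Y$. Choose $r$ and $g\in L$ with $r\alpha/b\in\Z$ and $r(K_Y+B+\frac\alpha bD)=\dv g$, and put
\[ \sigma=g^{-1}z^{r\alpha/b}(\omega_Y\wedge\dlog z)^r . \]
Since $1+\ord_E\omega_Y=a(E)+\ord_E(K_Y+B)$, Proposition \ref{ext}(ii) gives the second formula.

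The divisor of $\sigma$ is invariant. An invariant prime divisor of $S$ lies over a prime divisor $P\subset Y$, and its valuation $w$ has $\eps(w)=0$ and $e=q_P$. The inequality $B\ge B_D$ gives $A_\sigma(w)=q_P\,a(P)\le1$. So $\sigma$ has no zeros on $S$.
\end{proof}

\begin{example}
Let $Y$ be the canonical model of a variety of general type. Take $D=K_Y$, $b=1$, $B=0$ and $\alpha=-1$. Then $a(E)\ge1$ for all $E$, and the form $\sigma$ is admissible by \eqref{formula}. So admissibility covers the canonical rings of general type as well as the log terminal rings.
\end{example}

\section{Hypersurfaces with a prescribed canonical ring}

\begin{theorem}\label{main}
Let $R$ be a graded ring with an admissible form $\sigma$. Let $G$ be a finite group of graded automorphisms of $R$ which fixes $\sigma$. Then $R^G$ is isomorphic, as a graded algebra, to the canonical ring of a smooth projective variety.
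\end{theorem}

We first describe the construction. Write
\[ \alpha+1=l+\varphi,\qquad l\in\Z_{\ge0},\quad 0\le\varphi<1 . \]
Let $q$ be a common multiple of the degrees of a system of homogeneous generators of $R^G$. After replacing $\sigma$ by a power, we may assume that $\sigma$ is $r$-canonical, that $r\varphi\in\Z$, and that
\[ n:=r(1+\varphi)\ \text{ is divisible by } 2q,\qquad n\ge q(l+1)+l+7 . \]
Choose a nonzero $G$-invariant rational canonical form $\omega$ on $S$ of degree $0$; such a form can be pulled back from $\Spec R^G$. The function $s:=\omega^r/\sigma$ is $G$-invariant and has degree $-r\alpha$.

We adjoin $n-1$ variables $\xi=(\xi_1,\dots,\xi_{n-1})$, on which $G$ acts trivially. They have the following names and degrees:
\[ \deg y=l-1,\qquad \deg u_0=\dots=\deg u_l=-1,\qquad \deg v=1, \]
\[ \deg x_1=\dots=\deg x_N=0 . \]
If $\varphi=0$, the variables $u_0$ and $v$ are omitted. The number $N$ is determined by the total $n-1$. In both cases $N\ge q(l+1)+3$.

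Let $F\subset K(\xi)$ be the field of elements of degree $0$. The monomial $t:=(\xi_1\cdots\xi_{n-1})^{-1}$ has degree $1$, so $K(\xi)=F(t)$. Define a canonical form $\eta$ of $F$ by
\[ \eta\wedge\dlog t=\omega\wedge\dlog\xi_1\wedge\dots\wedge\dlog\xi_{n-1}. \]

Let $V=\bigoplus_\mu V_\mu\subset F$ be the sum of the spaces in the following table. The two columns containing $u_0$ are omitted if $\varphi=0$.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c|c|c|c|c}
V_\mu & \C\cdot1 & \C\,x_i^n & R^G_n\,u_j^n\ (j\ge1) & R^G_n\,u_0^n & \C\,(u_0v)^{n/2} & \C\,s\,y^rv^{r\varphi}\\ \hline
\beta_\mu & \frac1n & \frac1n & \frac1n & \frac\varphi n & \frac{2(1-\varphi)}n & \frac1r
\end{array}
\]
The index $\mu\in\Z^{n-1}$ is the exponent of the monomial in $\xi$. These $n$ exponents are the vertices of a simplex, and the positive numbers $\beta_\mu$ satisfy
\begin{equation}\label{bary}
\sum_\mu\beta_\mu=1,\qquad\sum_\mu\beta_\mu\,\mu=\one:=(1,\dots,1).
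\end{equation}

For a prime divisor $E$ on a smooth model of $F$, let $\ord_EV$ be the minimum of $\ord_E$ on $V$. The following inequality is the main point of the proof.

\begin{prop}\label{ineq}
For every such $E$ and every nonzero $\psi\in R_m$ one has
\begin{equation}\label{key}
\ord_E(\psi t^{-m})+m\,(\ord_E\eta-\ord_EV)\ge0 .
\end{equation}
\end{prop}

\begin{proof}
Let $w$ be the monomial extension of $\ord_E$ to $F(t)$ with $w(t)=\theta\in\Z$. Its restriction $w_K$ to $K$ is invariant. Increasing $\theta$ by $1$ increases the level of $w_K$ by $1$, so we may choose $\theta$ such that
\[ 0\le\eps:=\eps(w_K)<1 . \]
Then $w(\psi)\ge0$. The left side of \eqref{key} equals $w(\psi)+m(\ell-1)$, where
\[ \ell:=A_{\eta\wedge\dlog t}(w)+\sum_iw(\xi_i)-h,\qquad h:=\ord_EV . \]
The number $\ell$ is an integer, so it suffices to prove that $\ell>0$.

By Proposition \ref{ext}(i),
\[ A_{\eta\wedge\dlog t}(w)\ge A_\omega(w_K)=A_\sigma(w_K)+\frac{w(s)}r . \]
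Let $h_\mu$ be the minimum of $w$ on $V_\mu$, so that $h=\min_\mu h_\mu$. By Remark \ref{level}, $h_\mu=n(\eps+w(u_j))$ for the summand $R^G_nu_j^n$. Hence \eqref{bary} gives
\[ \sum_\mu\beta_\mu h_\mu=\sum_iw(\xi_i)+\frac{w(s)}r+(l+\varphi)\eps . \]
Combining these relations, we get
\begin{equation}\label{est}
\ell\ \ge\ A_\sigma(w_K)+\sum_\mu\beta_\mu(h_\mu-h)-(l+\varphi)\eps .
\end{equation}

Let $\lambda\in[0,1)$ be the fractional part of $-h/n$. Each number $(h_\mu-h)/n$ is nonnegative. Modulo $\Z$ it equals $\lambda$ for the summands $\C x_i^n$, and $\lambda+\eps$ for the summands $R_n^Gu_j^n$. There are two cases.
\begin{itemize}
\item If $\lambda+\eps<1$, the summands $R_n^Gu_j^n$ contribute at least $(l+\varphi)(\lambda+\eps)$ to the sum in \eqref{est}.
\item If $\lambda+\eps\ge1$, then $\lambda\ge1-\eps\ge1/q$. The summands $\C x_i^n$ with $i<N$ contribute at least $(N-1)/q\ge l+1$.
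\end{itemize}
In both cases the sum is at least $(l+\varphi)\eps$, so $\ell\ge A_\sigma(w_K)$. If $w_K$ is nontrivial, this is positive because $\sigma$ is admissible.

Suppose that $w_K$ is trivial. Then $\eps=0$, and \eqref{est} gives $\ell>0$ unless all $h_\mu$ are equal. In that case all $h_\mu$ vanish, because $1\in V$. The nonzero exponents $\mu$ are linearly independent, so all $w(\xi_i)$ vanish. Now $\ell>0$ by Proposition \ref{ext}(iii).
\end{proof}

Let $T$ be the torus with coordinates $\xi$. Let $S_0\subset S$ be a nonempty smooth open subset, invariant under $G\times\C^*$, on which $s$ is regular. The variety $W_0=\{t=1\}\subset S_0\times T$ is a model of $F$, and $S_0\times T\cong W_0\times\C^*$. Choose a smooth projective $G$-variety $W\supset W_0$ on which $V$ defines a morphism.

Let $f\in V$ be general, and let $X\subset W$ be the corresponding member of the base point free system. Thus
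\[ \dv f=X+\sum_E(\ord_EV)\,E . \]
By Bertini's theorems $X$ is smooth, and it is irreducible because $V$ contains $1$, $x_1^n$ and $x_2^n$. It is preserved by $G$. The hypersurface
\[ Z=\{f=0\}\subset S_0\times T \]
dominates $S$ and has function field $\C(X)(t)$.

By Proposition \ref{ineq}, for $\psi\in R_m$ the form $\psi t^{-m}(\eta/f)^m$ is a section of $m(K_W+X)$. Taking residues gives a $G$-equivariant homomorphism of graded algebras
\begin{equation}\label{hom}
R\longrightarrow R(X),\qquad \psi\longmapsto\psi\,t^{-m}\Big(\Res_X\frac\eta f\Big)^m .
\end{equation}
It is injective because $Z$ dominates $S$. To study its image we use the form
\[ \Omega:=\Res_Z\frac{\omega\wedge d\xi_1\wedge\dots\wedge d\xi_{n-1}}f=\pm\,t^{-1}\Big(\Res_X\frac\eta f\Big)\wedge\dlog t . \]

\begin{prop}\label{poles}
Let $0\ne\rho\in H^0(X,mK_X)$ with $m\ge1$. Write $\rho=\psi t^{-m}(\Res_X\eta/f)^m$, where $\psi\in\C(Z)$ is homogeneous of degree $m$.

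{\rm (i)} Let $Q$ be an invariant prime divisor on a normal $\C^*$-equivariant model of $Z$, and assume $\eps(\ord_Q|_K)=0$. Then $\psi\,\Omega^m$ has no pole along $Q$.

{\rm (ii)} If $\psi\in K$, then $\psi\in R_m$.
\end{prop}

\begin{proof}
(i) The invariant valuation $\ord_Q$ of $\C(X)(t)$ is a monomial extension of its restriction $w_0$ to $\C(X)$. If $w_0$ were trivial, then $\ord_Q$ would be a nonzero multiple of the degree on homogeneous elements, and its level would be nonzero. So $w_0$ is nontrivial, and $A_\rho(w_0)\ge1$ because $\rho$ is regular on $X$. Since $\psi\Omega^m=\pm\rho\wedge(\dlog t)^m$, Proposition \ref{ext}(ii) gives $A_{\psi\Omega^m}(\ord_Q)\ge1$.

(ii) If $\dim R=1$, then $R=\C[z]$ and the claim is clear. Otherwise, since $R$ is normal and $\psi$ is homogeneous, it suffices to show that $\ord_P\psi\ge0$ for each invariant prime divisor $P\subset S$.

Choose a homogeneous $\pi\in K$ with $\ord_P\pi=\ord_P\omega$, and replace the coordinate $y$ by $y'=\pi y$. This replaces $\omega$ by $\omega/\pi$, which generates the canonical sheaf along $P$. It replaces $s$ by $(\omega/\pi)^r/\sigma$, which is regular along $P$ because $\sigma$ has no zeros. So in the new coordinates all coefficients of $f$ are regular at the generic point of $P$.

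The derivative $\partial f/\partial x_1$ is invertible on the torus. Hence the hypersurface $f=0$ is smooth over $S$ near the generic point of $P$, and its fibre there is nonempty. A component of this fibre gives an invariant divisor $Q$ with $\ord_Q|_K=\ord_P$ and $\ord_Q\Omega=0$. As $P$ is not the vertex, (i) gives $\ord_P\psi\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Every nonconstant monomial of $f$ has total degree $n$ in the $n-1$ variables $\xi$. Homogenizing with a variable $x_0$ gives a hypersurface $\overline Z\subset\PP^{n-1}_K$ of degree $n$. Its singular locus lies in $\{x_0=\dots=x_N=0\}$. So $\overline Z$ is normal, and it is the closure of the generic fibre of $Z\to S$. Its canonical sheaf is generated by $\Res(d\xi/f)$.

Let $\rho$ and $\psi$ be as in Proposition \ref{poles}. A polar divisor of $\psi$ on $\overline Z$ would define an invariant divisor whose valuation is trivial on $K$, and along which $\psi\Omega^m$ has a pole. This is excluded by Proposition \ref{poles}(i). Hence $\psi\in H^0(\overline Z,\mathcal O)=K$, and $\psi\in R_m$ by Proposition \ref{poles}(ii). So \eqref{hom} is an isomorphism.

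It remains to pass to invariants. We make the action free by means of translations, as in \cite{ETW22} for cyclic groups; compare also \cite{AK57}. Fix an elliptic curve $C_0$. For each cyclic subgroup $H\subset G$ choose an injective homomorphism $\iota_H\colon H\to C_0$, and put
\[ \mathcal A_H=\{\,a\colon G\to C_0\;:\;a(hg)=a(g)+\iota_H(h)\ \text{ for } h\in H,\ g\in G\,\}. \]
This variety is isomorphic to a power of $C_0$. The group $G$ acts on it by right translation of the argument, and $H$ acts freely. So $G$ acts freely on $\mathcal A=(\prod_H\mathcal A_H)^{|G|}$. It acts trivially on $H^0(\mathcal A,K_{\mathcal A})$, since the character of this action is a $|G|$-th power. Therefore $(X\times\mathcal A)/G$ is a smooth projective variety with canonical ring $R(X)^G\cong R^G$.
\end{proof}

By Example \ref{lt} we obtain:

\begin{cor}\label{klt}
Every log terminal graded ring is the canonical ring of a smooth projective variety. In particular, this holds for every Gorenstein graded ring with rational singularities, such as a polynomial ring with arbitrary positive integral weights.
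\end{cor}

\section{Kodaira dimension one and rings generated in degree one}

We use the following results of Ambro. Let $g\colon X\to Y$ be a surjective morphism with connected fibres between normal projective varieties. Let $(X,\Theta)$ be a klt pair, with $\Theta$ not necessarily effective, such that $K_X+\Theta\sim_\Q g^*H$. Assume that $h^0=1$ for the round-up of the discrepancy divisor on a log resolution of the generic fibre. For a prime divisor $P\subset Y$, let $c_P$ be the log canonical threshold of $g^*P$ over the generic point of $P$. Put $B_Y=\sum(1-c_P)P$ and $M_Y=H-K_Y-B_Y$.
\begin{itemize}
\item If $Y$ is a curve, then $M_Y$ is semiample \cite[Theorem 0.1]{Amb04}.
\item If $\Theta\ge0$, there is an effective $M'\sim_\Q M_Y$ such that $(Y,B_Y+M')$ is klt \cite[Theorem 4.1 and its proof]{Amb05}.
\end{itemize}

\begin{prop}\label{nec}
Let $X$ be a smooth projective variety with $R(X)=R(Y,D,b)$ and $\dim Y\ge1$. Assume that $\dim Y=1$ or that $X$ has a good minimal model. Then there is a $\Q$-divisor $B\ge B_D$ such that $(Y,B)$ is klt and $b(K_Y+B)\sim_\Q D$.
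\end{prop}

\begin{proof}
In the first case, replace $X$ by a smooth model with a morphism $g\colon X\to Y$. In the second case, replace $X$ by its good minimal model, which also has such a morphism. The element $z$ in \eqref{dem} is a rational $b$-canonical form on $X$, and
\[ \dv z=g^*D+\Phi , \]
where $k\Phi$ is the fixed part of $|kbK_X|$ for sufficiently divisible $k$.

In the second case $\Phi=0$. In the first case the support of $\Phi$ contains no whole fibre. Indeed, if $\Phi\ge\delta g^*P$ with $\delta>0$, then $H^0(Y,k(D+\delta P))=H^0(Y,kD)$ for all sufficiently divisible $k$, contrary to Riemann--Roch.

So over each prime divisor $P\subset Y$ there is a component $Q$ of $g^*P$ which dominates $P$ and does not occur in $\Phi$. Let $e$ be its multiplicity. Then $e\cdot\ord_PD=\ord_Qz$ is an integer, so $q_P$ divides $e$.

Apply the results above with $\Theta=-\Phi/b$ and $H=D/b$. The condition on the generic fibre holds because this fibre has Kodaira dimension $0$. We have $0<c_P\le1/e\le1/q_P$, so $B_Y\ge B_D$. In both cases we can take $B=B_Y+M'$ with a suitable effective $M'\sim_\Q M_Y$.
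\end{proof}

\begin{theorem}\label{curve}
Let $C$ be a smooth projective curve, $D$ a $\Q$-divisor of positive degree on $C$, and $b\ge1$. The ring $R=R(C,D,b)$ is the canonical ring of a smooth projective variety if and only if \eqref{cond} holds. Every canonical ring of a variety of Kodaira dimension one is of this form.
\end{theorem}

\begin{proof}
The last statement is \eqref{dem}. Condition \eqref{cond} holds if and only if there is a divisor $B\ge B_D$ with coefficients less than $1$ and $b(K_C+B)\sim_\Q D$. So it is necessary by Proposition \ref{nec}. Assume now that it holds.

If $\deg(K_C+B_D)<0$, then $C=\PP^1$ and $K_C+B_D\sim_\Q-\frac\alpha bD$ with $\alpha>0$. The form given by Proposition \ref{dict} is admissible, and Theorem \ref{main} applies.

Let $\deg(K_C+B_D)\ge0$. Let $\sigma$ be the form of weight $-1$ attached to $B$ by Proposition \ref{dict}. We write $R$ as a ring of invariants in the manner of Pinkham \cite{Pin77}. There is a finite cover $\pi\colon C'\to C$ whose ramification index is exactly $q_P$ at every point over each $P\in C$ \cite{Fox52}. The genus of $C'$ is positive. After a further \'etale cover we may therefore assume that $b$ divides the degree of the integral divisor $\pi^*D$. Then
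\[ \pi^*D=bD'+\dv a \]
for some integral divisor $D'$ and some $a\in\C(C')$.

Let $R'=R(C',D',1)$, with variable $z'$. Setting $z=a\,z'^{\,b}$ gives a finite graded extension $R\subset R'$. The valuation of the invariant divisor of $\Spec R'$ over a point $P'\in\pi^{-1}(P)$ has level $0$ and restricts to $q_P\ord_P$ on $\C(C)$. So its restriction to $K$ is the valuation of the invariant divisor of $S$ over $P$. Thus $R\subset R'$ is unramified in codimension one.

Let $K''$ be the Galois closure over $K$ of the fraction field of $R'$, and let $G$ be its Galois group. The field $K''$ is a compositum of conjugate subfields of $\overline{\C(C)}(z^{1/b})$, each generated by homogeneous elements. Hence the integral closure $R''$ of $R$ in $K''$ is a graded ring, $G$ preserves its grading, and $R=(R'')^G$. The extension $R\subset R''$ is again unramified in codimension one. So $\sigma$ pulls back to a $G$-invariant boundary form of weight $-1$ on $R''$.

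Let $w$ be a nontrivial invariant valuation of $K''$ with $0\le\eps(w)<1$. Its level can be computed in $R'$, where it is an integer by \eqref{formula}. Hence $\eps(w)=0$. Since $(C,B)$ is klt, \eqref{formula} gives $A_\sigma(w)=A_\sigma(w|_K)>0$. So $\sigma$ is admissible on $R''$, and Theorem \ref{main} shows that $R$ is a canonical ring.
\end{proof}

\begin{example}
The plurigenera of varieties whose Iitaka fibration has base $\PP^1$ are exactly the sequences
\[ P_m=0\ \ (b\nmid m),\qquad P_{bk}=\max\Big(0,\;1+\sum_i\lfloor kd_i\rfloor\Big), \]
where $d_1,d_2,\dots$ are finitely many rational numbers, with denominators $q_1,q_2,\dots$, such that
\[ \sum_id_i>0,\qquad \sum_id_i\ge b\Big(\sum_i\Big(1-\frac1{q_i}\Big)-2\Big). \]
\end{example}

\begin{example}
Let $p\ge5$ be prime to $6$. Give $\C[a_1,a_2,a_3]/(a_1^2+a_2^3+a_3^p)$ the weights $(3pb,2pb,6b)$. Here $\deg D=\frac1{6p}$ and $\deg(K_C+B_D)=\frac{p-6}{6p}$. So this ring is a canonical ring if and only if $p=5$, or $p=7$ and $b=1$.
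\end{example}

\begin{theorem}\label{standard}
Let $R$ be a graded ring generated by $R_1$, with $\dim R\ge2$, and let $H$ be a hyperplane section of $Y=\Proj R$. The following conditions are equivalent:

{\rm (i)} $R$ is the canonical ring of a smooth projective variety which has a good minimal model;

{\rm (ii)} $H\sim_\Q K_Y+B$ for some $B\ge0$ such that $(Y,B)$ is klt.
\end{theorem}

\begin{proof}
We have $R=R(Y,H,1)$, so (i) implies (ii) by Proposition \ref{nec}.

Assume (ii), and let $\sigma$ be the form of weight $-1$ given by Proposition \ref{dict}. All levels are integers, so $\sigma$ is admissible by \eqref{formula}. Apply the construction of Section 3 with $G$ trivial. Here $l=\varphi=0$ and $r=n$. So the general fibre of the Iitaka fibration $X\dashrightarrow Y$ is birational to the Fermat hypersurface of degree $n$ in $\PP^{n-1}$, which is its own good minimal model. By \cite[Theorem 4.4]{Lai11}, a smooth projective variety has a good minimal model if the general fibre of its Iitaka fibration has one.
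\end{proof}

\section{Ehrhart rings and Fine interiors}

\begin{definition}[see \cite{Reid87,Bat17}]
Let $M$ be a lattice and $\Delta\subset M_\R$ a lattice polytope of full dimension. The \emph{Fine interior} $F(\Delta)$ is the set of $x\in M_\R$ such that
\[ \langle x,\nu\rangle\ge1+\min_\Delta\,\langle\,\cdot\,,\nu\rangle\qquad\text{for all } 0\ne\nu\in\mathrm{Hom}(M,\Z). \]
\end{definition}

In a fixed lattice, Fine interiors are special. For example, the Fine interior of a lattice polygon has integral vertices \cite[Proposition 2.9]{Bat17}. There is no such restriction if the lattice is allowed to grow.

\begin{theorem}\label{fine}
Let $\Pi\subset\R^d$ be a nonempty rational polytope.

{\rm (i)} There is a smooth projective variety $X$ with $P_m(X)=|m\Pi\cap\Z^d|$ for all $m\ge0$.

{\rm (ii)} There are a lattice polytope $\Delta\subset M_\R$ and an affine bijection $\Pi\to F(\Delta)$ which induces bijections $m\Pi\cap\Z^d\to mF(\Delta)\cap M$ for all $m\ge1$.
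\end{theorem}

\begin{proof}
Identify $\Pi$ with $\Pi\times\{1\}\subset\R^{d+1}$. Let $\mathcal C$ be the cone over $\Pi$, and let $M_0$ be the lattice of integral points in its linear span. The ring $R=\C[\mathcal C\cap M_0]$ is graded by the last coordinate, and $\dim R_m=|m\Pi\cap\Z^d|$.

Let $\nu_1,\nu_2,\dots$ be the primitive inner normals of the facets of $\mathcal C$, and let $D_1,D_2,\dots$ be the corresponding toric divisors. Choose a rational point $p$ with $0<\langle p,\nu_i\rangle\le1$ for all $i$. The toric pair $\big(S,\sum(1-\langle p,\nu_i\rangle)D_i\big)$ is klt. So (i) follows from Corollary \ref{klt}.

For (ii), apply the construction of Section 3 with $G$ trivial, with $\omega$ the invariant form of the torus of $S$, and with $\sigma=\chi^{rp}\omega^r$. Then $s=\chi^{-rp}$. The field $F$ is the function field of a torus whose character lattice $M$ is the degree $0$ part of $M_0\oplus\Z^{n-1}$. The form $\eta$ is invariant on this torus, and $V$ is spanned by characters. Let $\Delta$ be the convex hull of these characters. It projects onto a simplex of dimension $n-1$. Since $\alpha>0$, we have $l\ge1$, and the fibre over the exponent of $u_1^n$ is $n\Pi$. So $\Delta$ has full dimension.

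It suffices to prove that $F(\Delta)=\Pi\times\{\one\}$. Let $a$ be a lattice point of $m\Pi$, and let $E$ be the toric divisor of a primitive vector $\nu$. For $\psi=\chi^a$, inequality \eqref{key} reads
\[ \langle(a,m\one),\nu\rangle\ge m\Big(1+\min_\Delta\,\langle\,\cdot\,,\nu\rangle\Big). \]
Hence $\Pi\times\{\one\}\subset F(\Delta)$.

Conversely, let $(a,c)\in F(\Delta)$. The functionals used below are nonzero on $M$, since they do not vanish on $\Pi\times\{\one\}$. Each coordinate $c_j$ has minimum $0$ on $\Delta$, and $-\sum c_j$ has minimum $-n$. So $c_j\ge1$ for all $j$ and $\sum c_j\le n-1$. This forces $c=\one$, and hence $\deg a=1$.

Let $c_y$ be the coordinate belonging to $y$. The functional $\langle a,\nu_i\rangle+c_y$ has minimum $0$ on $\Delta$, because $\langle p,\nu_i\rangle\le1$. Therefore $\langle a,\nu_i\rangle\ge0$ for all $i$, that is, $a\in\Pi$.
\end{proof}

\section{Varieties of general type}

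Changing one term of $f$ makes the fibres of general type without affecting their first plurigenera. The new fibre is a weighted hypersurface with two consecutive weights, similar to those in \cite{BPT13}.

\begin{theorem}\label{gt}
Let $R$ be a log terminal graded ring and let $k\ge1$. There are a smooth projective variety $X$ of general type and an injective graded homomorphism $R\to R(X)$ which is bijective in all degrees $m\le k$.
\end{theorem}

\begin{proof}
Adjoin to $R$ a variable of degree $p>k$, with $p$ prime to $b$. This does not change the degrees $m\le k$. For rational $\kappa\in(0,1]$, the product of $(S,\Gamma)$ with $(\mathbb A^1,(1-\kappa)[0])$ is klt, and its boundary form has weight $\alpha+\kappa p$. We choose $\kappa$ so that this weight is an integer. Thus we may assume that $b=1$ and $\varphi=0$.

Carry out the construction of Section 3 with $G$ trivial and $n=r=2e$, where $e>k$, with one change. Add a variable $x_{N+1}$ of degree $0$, and replace the summand $\C x_N^n$ of $V$ by
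\[ \C\,x_N^{n+2}\oplus\C\,x_{N+1}^{n+2}. \]
The exponents are again the vertices of a simplex. Relations \eqref{bary} hold with $\beta_\mu=\frac1{n+2}$ for the two new summands and $\beta_\mu=\frac2n-\frac2{n+2}>0$ for the constants. The proofs of Propositions \ref{ineq} and \ref{poles} apply without change. So we obtain a variety $X$ and the injection \eqref{hom}.

The generic fibre of $Z\to S$ has as its closure a diagonal hypersurface
\[ \overline Z\subset\PP_K\big(1,\,e,\,e,\,\underbrace{e+1,\dots,e+1}_{2e-2}\big) \]
of degree $2e(e+1)$. It is quasi-smooth and well formed, and the sum of the weights is $2e(e+1)-1$. Hence $K_{\overline Z}=\mathcal O(1)$, and $\Res(d\xi/f)$ corresponds to the coordinate $x_0$ of weight $1$ \cite{IF00}.

Let $\rho$ and $\psi$ be as in Proposition \ref{poles}, with $m\le k$. By part (i) of that proposition, $\psi x_0^m$ is a section of $\mathcal O_{\overline Z}(m)$. Since $m<e$, it is a multiple of $x_0^m$. So $\psi\in K$, and $\psi\in R_m$ by part (ii). This proves bijectivity in degrees $m\le k$.

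The singularities of $\overline Z$ have transversal types $\frac1{e+1}(1,-1,-1)$ and $\frac1e(1,\dots,1)$, the latter with $2e-1$ entries. Both are canonical by the Reid--Tai criterion \cite{Reid87}. So $\overline Z$ is of general type.

As $b=1$, we have $\C(Z)=\C(X)(z)$ and $K=L(z)$. Thus the generic fibre of $X\dashrightarrow Y$ becomes birational to $\overline Z$ over $K$, and it is of general type. The map $X\dashrightarrow Y$ is given by pluricanonical forms, so it factors through the Iitaka fibration of $X$. Very general fibres of the Iitaka fibration have Kodaira dimension $0$. A variety of general type is not covered by positive-dimensional subvarieties of Kodaira dimension $0$. Hence these fibres are points, and $X$ is of general type.
\end{proof}

A \emph{numerical semigroup} is a submonoid of $\Z_{\ge0}$ with finite complement.

\begin{cor}\label{semi}
A subset $\Lambda\subset\Z_{\ge0}$ equals $\{m:P_m(X)>0\}$ for some smooth projective variety $X$ if and only if it is a submonoid. The variety $X$ can be chosen of general type if and only if $\Lambda$ is a numerical semigroup.
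\end{cor}

\begin{proof}
The conditions are necessary because $R(X)$ is a domain, and because all large multiples of a big divisor are effective. The monoid $\{0\}$ is realized by $\PP^1$.

Any other submonoid $\Lambda$ has finitely many positive generators. Let $R$ be the polynomial ring with these generators as weights, so that $R_m\ne0$ exactly for $m\in\Lambda$. The first statement follows from Corollary \ref{klt}. For the second, apply Theorem \ref{gt} with $k$ larger than every element of $\Z_{\ge0}\setminus\Lambda$.
\end{proof}

\end{document}
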